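\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\B}{{\mathbb{B}}}
\newcommand{\SD}{{\mathcal{D}}}
\newcommand{\SF}{{\mathcal{F}}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\sse}{\subseteq}
\newcommand{\lr}{\longrightarrow}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\title{Classification of Horizontal Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\SD$ be a bracket--generating distribution, such as an Engel or a contact structure, on a manifold of dimension at least four. We prove that a one--dimensional foliation which is homotopic to one tangent to $\SD$ is made tangent to $\SD$ by a $C^0$--small isotopy. Hence $\SD$ imposes only a homotopical restriction on the non--singular dynamics it contains. When the leaves are required to be regular, the h--principle is also parametric and relative. It fails in dimension three.
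\end{abstract}
\maketitle

\section{Introduction}

A distribution $\SD\sse TM$ is bracket--generating if its sections and their iterated Lie brackets span $TM$, and a curve or a line field tangent to $\SD$ is said to be horizontal. Casals and del Pino \cite{CP} proved that the horizontal knots of an Engel structure satisfy an h--principle once the orbits of its kernel are discarded. Mart\'inez-Aguinaga and del Pino \cite{MP} extended this to the regular knots of any bracket--generating distribution of constant growth in dimension at least four. Both proofs use the empty space around the knot. In this article we solve the problem in which there is no empty space: the curves are the leaves of a foliation, and a single diffeomorphism has to make all of them horizontal.

\begin{theorem}\label{thm:existence}
Let $\SD$ be a smooth bracket--generating distribution on a manifold $M$ of dimension $n\geq4$, and let $L$ be a line field homotopic to a horizontal line field. Then there is an arbitrarily $C^0$--small isotopy $\phi_s$ of $M$, with $\phi_0=\id$, such that $(\phi_1)_*L\sse\SD$.
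\end{theorem}

The homotopical hypothesis is clearly necessary, and nothing is assumed about the growth vector of $\SD$ or the dynamics of $L$. In particular, every non--singular vector field in the homotopy class of a section of $\SD$ is \emph{smoothly conjugate} to a section of $\SD$. For instance, a diffeomorphism of the Engel space $(\R^4,\ker(dy-zdx)\cap\ker(dz-wdx))$, uniformly close to the identity, turns all the lines parallel to the $y$--axis into Engel curves.

In order to classify the solutions we must, as in \cite{CP,MP}, exclude the rigid curves of \cite{BH}. A horizontal line field, locally spanned by $V$, will be called \emph{regular} if the vector fields $\ad_V^jX$, with $j\geq0$ and $X$ a section of $\SD$, span $TM$ at every point. This is a generic condition, by Lemma \ref{lem:genericity}. For a fixed line field $L$ consider
$$\SF^r(L,\SD)=\{\phi\in\Diff(M):\phi_*L\mbox{ is horizontal and regular}\}$$
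and the formal space
$$\SF^f(L,\SD)=\{(\phi,(L_s)_{s\in[0,1]}):\phi\in\Diff(M),\ L_s\mbox{ line fields},\ L_0\sse\SD,\ L_1=\phi_*L\},$$
both with the $C^\infty$--topology. The scanning map assigns to $\phi$ the constant path $L_s=\phi_*L$.

\begin{theorem}\label{thm:main}
Let $\SD$ be a smooth bracket--generating distribution on a closed manifold $M$ of dimension $n\geq4$. For every line field $L$, the scanning map
$$\SF^r(L,\SD)\lr\SF^f(L,\SD)$$
is a weak homotopy equivalence.
\end{theorem}

The relative and $C^0$--close version is Theorem \ref{thm:lifting} below. Some regularity assumption is needed. Indeed, the kernel $L$ of an Engel structure may have a closed orbit which is isolated among Engel knots \cite{CP,PP}, and then the identity is a solution that cannot be joined through solutions to a regular one. For a contact structure, on the other hand, every horizontal line field is regular, and Theorem \ref{thm:main} has no exceptions. As a non--vanishing Legendrian vector field is linearly homotopic to any Reeb field, we also obtain:

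\begin{corollary}
Let $(M,\xi)$ be a cooriented contact manifold of dimension at least five such that $\xi$ has a non--vanishing section. A non--singular vector field is isotopic to a section of $\xi$ if and only if it is homotopic to a Reeb field. In particular, every Reeb flow of $\xi$ is smoothly conjugate to a flow tangent to $\xi$.
\end{corollary}

Flows tangent to plane fields in dimension three were studied by Etnyre and Ghrist \cite{EG} and by Pia \cite{Pi}. There the dynamics is constrained, and in Section \ref{sec:three} we check that the bound $n\geq4$ is sharp. In higher dimensions the closest result known to us, apart from \cite{CP,MP}, is the theorem of Agrachev and Caponigro \cite{AC} that a diffeomorphism of a closed manifold isotopic to the identity is a product of horizontal flows. Their time variable is external to the manifold, so each horizontal direction can be used repeatedly. For us time is one of the coordinates of $M$, and each point is visited only once.

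The proof reduces the problem to building a horizontal plug with prescribed holonomy and no trapped orbits. Plugs go back to Wilson \cite{Wi}, and the idea of a controller, a local model that stores displacements transverse to $\SD$, comes from \cite{CP,MP}. We also use the standard fragmentation of diffeomorphisms, and averaging over fast flows as in geometric control theory \cite{JK}. The new ingredients are a controller that acts on all the orbits at once (Subsection \ref{ssec:controllers}) and a construction that propagates its effect over long distances (Subsection \ref{ssec:tracks}).

\section{Preliminaries}\label{sec:pre}

All families are parametrised by a cube $P$ and are continuous in the $C^\infty$--topology.

\subsection{Regular line fields}

The following lemma is essentially due to Coron \cite{Co}; see \cite{PS,Bh} for its analogue for curves. We include a proof.

\begin{lemma}\label{lem:genericity}
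Let $(M,\SD)$ be bracket--generating, $\phi_\kappa:U\lr M$ a family of open embeddings, and $L_\kappa\sse\phi_\kappa^*\SD$ a family of line fields. Let $\Sigma\sse U\times P$ be the closed set where regularity fails, and suppose that $\Sigma$ is compact or that $P$ is a point. Then the family becomes regular after an arbitrarily $C^\infty$--small horizontal perturbation supported in any given neighbourhood of $\Sigma$.
\end{lemma}

\begin{proof}
Regularity along a compact set is an open condition. By cutting off and inducting over a locally finite covering, it therefore suffices to prove density locally. After pushing forward to $M$ and smoothing in $\kappa$, we have a smooth family of non--vanishing fields $V=\sum v_iX_i$, where $(X_i)$ is a local frame of $\SD$.

Given a control $u(t)=(u_i(t))$, let $\Phi_t$ be the flow of $\sum u_i(t)X_i$. Call $u$ \emph{good} at $p$ if the Taylor coefficients at $t=0$ of the curves $(\Phi_t^*X_i)(p)$ span $T_pM$. These coefficients are universal Lie polynomials in the $X_i$, depending polynomially on the jet of $u$. Equivalently, no non--zero solution $\lambda(t)$ of the adjoint linearised equation annihilates $\SD$ to infinite order at $t=0$. If $u(t)=v(\exp(tV)p)$, the adjoint equations of $u$ and $V$ differ by the term $\sum\lambda(X_i)dv_i$. Hence $V$ is regular at $p$ if and only if this $u$ is good.

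\emph{Good controls exist.} Suppose that the brackets of length at most $l$ span $T_pM$, and consider the free nilpotent group of step $l$ with generators $e_i$. The vectors $\Ad_ge_i$ span an ideal containing the generators, which is the whole Lie algebra, and finitely many elements $g$ suffice for this. Choose a polynomial control $u$ whose trajectory $\gamma$ passes close to all of them. Then the Taylor coefficients of the polynomial curves $\Ad_{\gamma(t)}e_i$ span. Thus each bracket $X_I$ of length at most $l$ is a linear combination of the universal Lie polynomials of $u$, modulo brackets of length greater than $l$. For the control $\e u$, the same combination is a non--zero multiple of $X_I+O(\e)$. So $\e u$ is good at $p$ for small $\e>0$.

\emph{Every finite jet has a good extension.} Let $u$ be a polynomial of degree at most $N$ and let $u'$ be a good control. The reparametrised control $\hat u(t)=(N+2)t^{N+1}u'(t^{N+2})$ is good. Hence so is $\delta u(\delta t)+\hat u(t)$ for small $\delta>0$, and so is its reparametrisation $u(t)+\delta^{-1}\hat u(t/\delta)$, which has the same $N$--jet as $u$.

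Suppose now that $u$ is not good at $p$, and fix $N$. Some maximal minor of the Taylor coefficients is then a non--zero polynomial in the coefficients of the control of orders $N+1,\dots,N'$, with $p$ and the $N$--jet held fixed, and it vanishes at $u$. One of its partial derivatives therefore vanishes at $u$ and has non--zero differential in those variables. Repeating this with $N'$ in place of $N$ gives as many functions as we wish, taken from a countable list, that vanish at $(p,u)$ and have independent differentials there. Since $V\neq0$, the map from jets of $v$ to jets of $u$ is a submersion. The non--regular jets thus lie over countably many submanifolds of finite jet spaces, of codimension greater than $\dim M+\dim P$, and Thom transversality concludes the proof.
\end{proof}

\subsection{Boxes and plugs}

Set $d=n-1\geq3$. A \emph{box} is the space $\B=\R\times\R^d$, with coordinates $(t,p)$, endowed with a distribution $\SD$ for which $\dd_t$ is horizontal and regular. We regard the sections of $\SD\cap\ker dt$ as time--dependent vector fields $Y_t$ on $\R^d$. Regularity says that the derivatives $\dd_t^jY_t(p)$ span $\R^d$. In particular, so do the values $Y_t(p)$ when $t$ ranges over any open interval.

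A \emph{plug} is a non--vanishing horizontal vector field on $\B$ that equals $\dd_t$ outside of a compact set and all of whose orbits run from $t=-\infty$ to $t=+\infty$. Its support is that of its difference with $\dd_t$, and its \emph{holonomy} is the compactly supported diffeomorphism of $\R^d$ obtained by following the orbits. A small horizontal perturbation of a plug within a fixed compact set is again a plug, and the holonomy varies continuously.

A \emph{based family} of plugs, or of diffeomorphisms of $\R^d$, is a family indexed by $(\kappa,s)\in P\times[0,1]$, supported in a common compact set, and equal to $\dd_t$, or to the identity, for $s=0$.

\begin{lemma}\label{lem:correction}
Let $K\sse\R^d$ be compact and $J$ a bounded open interval. Every diffeomorphism $h$ supported in $K$ and sufficiently $C^1$--close to the identity is the holonomy of a plug $V_h$ supported in $J\times K$, which depends continuously on $h$ and satisfies $V_{\id}=\dd_t$. The same holds for a family of boxes.
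\end{lemma}

\begin{proof}
Choose sections $Y^1,\dots,Y^m$ of $\SD\cap\ker dt$, compactly supported in $J\times\R^d$, such that the vectors $\int Y^i_t(p)dt$ span for all $p\in K$. For a family of boxes they can be chosen continuously, using a partition of unity. Let $x(t;p,c)$ be the solution of $\dot x=\sum c_iY^i_t(x)$ that equals $p$ for $t\ll0$. Its final value is a submersion in $c$ at $c=0$. Restricting $c$ to the orthogonal complement of the kernel, the inverse function theorem gives a smooth map $c(p,p')$, with $c(p,p)=0$, for which the final value is $p'$. Put $g_t(p)=x(t;p,c(p,h(p)))$. These maps are $C^1$--close to the identity and equal to it outside of $K$, so they form an isotopy. Take $V_h=\dd_t+\dot g_t\circ g_t^{-1}$.
\end{proof}

\begin{lemma}\label{lem:rank}
Near any compact subset of a box there is a distribution $\langle\dd_t,Y\rangle\sse\SD$ of rank two for which $\dd_t$ is regular.
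\end{lemma}

\begin{proof}
Take a frame $Y^0,\dots,Y^m$ of $\SD\cap\ker dt$ and set $Y=\sum_i\cos(i\nu t)Y^i$, which does not vanish. There is an $l$ such that the $t$--derivatives of the $Y^i$ of order at most $l$ span on the compact set. Suppose that, for a sequence $\nu\to\infty$, a unit covector $\lambda_\nu$ annihilates all the $t$--derivatives of $Y$ at a point $(t_\nu,p_\nu)$ of that set. Divide the functions $x\mapsto\lambda_\nu(Y^i_{t_\nu+x/\nu}(p_\nu))$ by the largest absolute value of their derivatives of order at most $l$ at $x=0$. This number is at least a constant times $\nu^{-l}$, so a subsequence converges in $C^\infty_{\mathrm{loc}}$ to polynomials $p_i(x)$, not all zero. In the limit, an analytic function $\sum_i\cos(ix+\theta_i)p_i(x)$ with $\theta_0=0$ vanishes to infinite order. This is impossible.
\end{proof}

\subsection{Slabs and shears}\label{ssec:shears}

A \emph{slab} is a bounded set $\Omega=\{(t,p):p\in O,\ F_-(p)<t<F_+(p)\}$, with $O$ open and $F_-<F_+$ continuous. It \emph{precedes} a slab $\Omega'$ if $F_+\leq F'_-$ on $O\cap O'$.

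\begin{definition}
A based family of diffeomorphisms is \emph{attainable} in $\Omega$ if it is a $C^\infty$--limit, uniformly in the parameters, of holonomies of based families of plugs supported in $\Omega$.
\end{definition}

Attainability is preserved by limits. If $\Omega_i$ precedes $\Omega_j$ for all $i<j$, then plugs supported in these slabs combine into one plug, whose orbits meet the slabs in increasing order. Hence, if $h_i$ is attainable in $\Omega_i$, the product $h_m\cdots h_1$ is attainable in any slab containing all the $\Omega_i$.

Every based family is a limit of families which are the identity for $s\leq s_0$, with $s_0>0$, and when proving attainability we shall assume that it has this form. The end $g$ of a compactly supported isotopy can then be regarded as a based family too, by running the isotopy during $s\in[s_0/2,s_0]$. We say that $g$ is \emph{switched on}. With this convention, $h=g^{-1}(ghg^{-1})g$ is a factorisation of based families.

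Suppose that $\SD=\langle\dd_t,Y\rangle$ has rank two. The graph of a function $t=F(p)$, which we call a \emph{slice}, meets $\SD$ in a line field. It projects to the \emph{characteristic field} $Y_F(p)=Y_{F(p)}(p)$. A \emph{shear along $F$} is the time--one map of a compactly supported time--dependent field $u_rY_F$, $r\in[0,1]$. A \emph{word} is a product $\sigma_m\cdots\sigma_1$ of based families of shears along slices $F_1\leq\dots\leq F_m$. The slices may depend on the parameters, and the functions $u_r$ must vanish for $s=0$.

\begin{lemma}\label{lem:words}
A word is attainable in any slab that contains its slices over the supports of the corresponding functions $u_r$.
\end{lemma}

\begin{proof}
Reparametrise so that $u_r$ is compactly supported in $r\in(0,1)$. The function $t-F$ grows at unit speed along the horizontal field
$$\dd_t+\e^{-1}u_{(t-F)/\e}\big(Y_t+(Y_tF)\dd_t\big).$$
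So this field is a plug, it is supported in $\{F<t<F+\e\}$, and its holonomy converges to the shear as $\e\to0$. For a word, use the slices $F_j+j\e$.
\end{proof}

Thus shears cost no time, however large they are, but their slices cannot move down.

\section{Reduction and Extension}\label{sec:proof}

Theorems \ref{thm:existence} and \ref{thm:main} follow from a homotopy lifting property.

\begin{theorem}\label{thm:lifting}
Let $(M,\SD)$ be bracket--generating with $\dim M\geq4$, and let $\phi_\kappa:U\lr M$ be a family of open embeddings. Let $L_{\kappa,s}$, $s\in[0,1]$, be line fields on $U$, independent of $s$ outside of a compact set, such that $(\phi_\kappa)_*L_{\kappa,0}$ is horizontal and regular. Then there is a compactly supported family of diffeomorphisms $\psi_{\kappa,s}$ of $U$, arbitrarily $C^0$--close to the identity, such that $\psi_{\kappa,0}=\id$ and $(\phi_\kappa\psi_{\kappa,s})_*L_{\kappa,s}$ is horizontal and regular.
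\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Let $L_s$ join a horizontal line field $L_0$ to $L$. By Lemma \ref{lem:genericity} we may take $L_0$ regular. Choose $\rho:M\lr[0,1]$ so that the supports of $\rho$ and $1-\rho$ are each a locally finite disjoint union of compact sets. Apply Theorem \ref{thm:lifting} in disjoint neighbourhoods of these sets, first to the homotopy $L_{s\rho(x)}(x)$ and then to $L_{\rho(x)+s(1-\rho(x))}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider a map $(\phi_\kappa,L_{\kappa,s}):(P,\dd P)\lr(\SF^f,\SF^r)$. By Lemma \ref{lem:genericity}, after a homotopy relative to $\dd P$, all the $L_{\kappa,0}$ are regular. Apply Theorem \ref{thm:lifting} to $\phi_\kappa^*L_{\kappa,s}$. Then
$$\big(\phi_\kappa\psi_{\kappa,r},\ (\phi_\kappa\psi_{\kappa,r})_*\phi_\kappa^*L_{\kappa,r+s(1-r)}\big),\qquad r\in[0,1],$$
is a homotopy of maps of pairs that ends in $\SF^r$.
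\end{proof}

Theorem \ref{thm:lifting} in turn reduces to the following local statement.

\begin{proposition}\label{prop:plug}
Let $\iota_\kappa:\B\lr M$ be a family of open embeddings such that each $(\B,\iota_\kappa^*\SD)$ is a box. Every based family of diffeomorphisms $h_{\kappa,s}$ of $\R^d$ is the holonomy of a based family of regular plugs $V_{\kappa,s}$ for $\iota_\kappa^*\SD$.
\end{proposition}

\subsection{Reduction}\label{ssec:reduction}

Let us deduce Theorem \ref{thm:lifting} from Proposition \ref{prop:plug}. Fix a metric on $U$. By subdividing $[0,1]$ we may assume that each line $L_{\kappa,s}(x)$ stays within an angle $1/100$ of $L_{\kappa,0}(x)$. For small $\varrho$, cover the support of the homotopy by balls of radius $\varrho$. Divide them into $m$ classes, with $m$ independent of $\varrho$, so that within each class the concentric balls of radius $10\varrho$ are disjoint. Choose functions $\rho_j\geq0$, supported in the balls of class $j$, whose sum is at most $1$ and equals $1$ on the support of the homotopy. Set
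$$L^j_{\kappa,s,r}(x)=L_{\kappa,\,s(\rho_1+\dots+\rho_{j-1})(x)+r\rho_j(x)}(x).$$
Inductively on $j$, we lift this homotopy in $r$, with $(\kappa,s)$ as the parameter, and then restrict to $r=s$. Since $L^j_{\kappa,s,s}=L^{j+1}_{\kappa,s,0}$ and $L^m_{\kappa,s,s}=L_{\kappa,s}$, this lifts the given homotopy. Each lift will be supported in the enlarged balls of one class, so the total displacement is at most $20m\varrho$.

Consider one ball of class $j$. Take normal coordinates $(t,p)$ on the enlarged ball, rotated continuously with $\kappa$, in which all our line fields have slope less than $1/10$ with respect to $\dd_t$. The arcs $|t|<2\varrho$ of the leaves of $L^j_{\kappa,s,0}$ through the disc $\{t=0,|p|<2\varrho\}$ form a flow box containing the closed ball of radius $\varrho$. Identify it with $\B$, preserving the level sets of $t$. By the inductive hypothesis, the pull--back of $\SD$ makes it a box.

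In these coordinates $L^j_{\kappa,s,r}$ is spanned by a field $X$ with $dt(X)=1$, equal to $\dd_t$ outside of a compact set and for $r=0$. Proposition \ref{prop:plug} gives regular plugs $V$ with the same holonomy as $X$. Let $\Theta$ be the diffeomorphism of $\B$ that is the identity for $t\ll0$ and satisfies $\Theta_*X=V$. It is the identity for large $|p|$. As the holonomies agree, it has the form $(t+\delta(p),p)$ for $t\gg0$. Compose it with $(t,p)\mapsto(t-\chi(t)\delta(p),p)$, where $\chi$ rises slowly from $0$ to $1$ above the support of $V$. The result is compactly supported, is the identity for $r=0$, and takes $\langle X\rangle$ to $\langle V\rangle$. This is the required lift.\hfill$\square$

\subsection{Controllers}\label{ssec:controllers}

It remains to prove Proposition \ref{prop:plug}. In this subsection and the next we fix a box of rank two, $\SD=\langle\dd_t,Y\rangle$.

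A based family is \emph{$\eta$--small} if it is supported in a finite union of disjoint compact sets of diameter less than $\eta$. It is then a product of commuting \emph{pieces}, one for each set. No bound on its derivatives is imposed.

\begin{proposition}\label{prop:small}
For every slab $J\times O$ and compact set $K\sse O$ there is an $\eta>0$ such that all $\eta$--small families supported in $K$ are attainable in $J\times O$.
\end{proposition}

\subsubsection{Characteristic charts}\label{sssec:charts}

Fix $t_0\in J$. Each point of $K$ is the point $(-3/2,0)$ of a flow box of $\langle Y_{t_0}\rangle$ in $O$, with coordinates $(w,q)$, where $w\in[-5,5]$ runs along the leaves and $q$ lies in a ball of $\R^{d-1}$. Finitely many small neighbourhoods of such points cover $K$. Assign disjoint time intervals, very close to $t_0$, to the corresponding flow boxes. For small $\eta$ each piece lies in one of these neighbourhoods, so we can treat one flow box at a time.

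By Lemma \ref{lem:genericity}, there is a small function $u$ such that $Y+u\dd_t$ is regular. Its orbits through $\{t=t_1,w=-3/2\}$, where $t_1$ is in the assigned interval, sweep out a slice $F$ close to $t_1$. Replace $t$ by $t-F$, change $q$ slightly so that it is constant along $Y_F$, and normalise $dw(Y)=1$. We then have, for $|t|<\delta$ and $|w|<4$,
$$Y_t=\dd_w+Y_t^q,\qquad Y_0^q=0,$$
where the superscript denotes the $q$--component. Write $A(w,q)=\dd_tY^q_t|_{t=0}$. We claim that
\begin{equation}\label{eq:span}
\mbox{for each $q$, the vectors $A(w,q)$ span $\R^{d-1}$ when $w$ ranges over any open interval.}
\end{equation}
Indeed, along the slice the linearised flow of the regular field satisfies $d(\Delta q)/dw=A\,\Delta t$. If a covector $\lambda$ annihilated $A$ on an interval, $\lambda\cdot dq$ would be invariant along that arc and would annihilate $\SD$, contradicting regularity.

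We now have to treat $\eta$--small families supported in $W\times Q$, where $W\sse(-2,-1)$ is a compact interval and $Q$ is a compact set of values of $q$. We take $\delta$ small enough that, for all slices with $|F|<\delta$, the characteristics starting near $Q$ stay in the chart.

\subsubsection{Ample slices}

All our slices will vanish for $w\leq-1/2$. For such an $F$, let $(w,\gamma^F_q(w))$ be the characteristic with $\gamma^F_q(-1)=q$. We call $(w,q)\mapsto(w,\gamma^F_q(w))$ the \emph{coordinates adapted to $F$}. They agree with the original ones for $w\leq-1/2$, and in them
\begin{equation}\label{eq:variation}
Y_{F+\nu g}=\dd_w+\nu gA^F+O(\nu^2),\qquad A^F=(\dd_q\gamma^F_q)^{-1}\,\dd_tY^q_t|_{t=F}.
\end{equation}
A point $q$ is \emph{ample} for $F$ if every vector of $\R^{d-1}$ is a non--negative combination of the vectors $A^F(w,q)$, $w\in(0,1)$. This condition is open in $q$ and $F$. Fix a function $\beta(w)\in[0,1]$, supported in $(-1/2,3/2)$ and equal to $1$ on $[0,1]$.

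\begin{lemma}\label{lem:ample}
There are slices $F_1,\dots,F_m$ and $\tau_0>0$ with $F_1\geq0$, $F_i+\tau_0\beta\leq F_{i+1}$ and $F_m+\tau_0\beta<\delta/2$, such that each point of $Q$ is ample for some $F_i$.
\end{lemma}

\begin{proof}
First fix $q_0\in Q$ and write $A(w)=A(w,q_0)$. By \eqref{eq:span}, choose $w_1,\dots,w_{d-1}\in(0,1/3)$ such that the $A(w_i)$ form a basis, and $w_*\in(2/3,1)$ with $A(w_*)\neq0$. We claim that there is a function $u$, supported in $(1/3,2/3)$, and a \emph{nowhere zero} solution of $x'=uA$ such that $x(0)$ is a strictly negative combination of the $A(w_i)$ and $x(1)=A(w_*)$.

By \eqref{eq:span}, small controls supported in $(1/2,2/3)$ steer all points near $A(w_*)$ to $A(w_*)$ while avoiding the origin. A control supported in $(1/3,1/2)$ steers $-\sum A(w_i)$ to $A(w_*)$. Since $d-1\geq2$, a generic small translate of this last path avoids the origin. Concatenating gives the claim.

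Define the linear forms $\ell_w=u\langle x,\cdot\rangle/|x|^2$ and the slice $F=\ell_w(q-q_0)$, for $q$ near $q_0$. Along $q=q_0$, the matrix $T=\dd_q\gamma^F_q$ solves $T'=A\ell_wT$, and so $T(w)x(0)=x(w)$. Hence $A^F(w_i,q_0)=A(w_i)$ and $A^F(w_*,q_0)=x(0)$, which shows that $q_0$ is ample.

By openness and the compactness of $Q$ we obtain constants $a_0>0$ and $C\geq1$ with the following property. For all $q_0\in Q$ and $\tau\in[0,a_0]$ there is an $\ell$, supported in $w\in(0,1)$ and with $|\ell|\leq C$, such that for
$$F=\tau\beta+\ell_w\big(q-\gamma^{\tau\beta}_{q_0}(w)\big)$$
every $q$ with $|q-q_0|\leq a_0$ is ample and satisfies $|\gamma^F_q-\gamma^{\tau\beta}_{q_0}|\leq C|q-q_0|$.

For small $a$, take a finite subset of $Q$ whose open $a$--balls cover $Q$, and divide it into $m$ classes which are $10Ca$--separated, with $m$ independent of $a$. For the $i$th class put $\tau=5iC^2a$. The curves $\gamma^{\tau\beta}_{q_0}$ of this class remain $5Ca$--separated. Cut off each term $\ell_w(q-\gamma^{\tau\beta}_{q_0})$ between the distances $Ca$ and $2Ca$ from its curve, and let $F_i$ be the sum of $\tau\beta$ and these terms. The cut--off does not affect the characteristics with $|q-q_0|<a$, so those points are ample. The terms have disjoint supports, contained in $\{\beta=1\}$, and are bounded by $2C^2a$. The required inequalities therefore hold with $\tau_0=C^2a$ when $a$ is small.
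\end{proof}

\subsubsection{The controller}

The next lemma produces arbitrary slow motions in the region $w\in(-2,-1)$. Its hypothesis involves no derivatives in $q$, and the error that it leaves behind is independent of the motion.

\begin{lemma}\label{lem:controller}
Let $Q_0$ be a compact set of ample points for $F$. There are $c,\tau_1>0$ and a smooth time--dependent vector field $E_\tau$, $\tau\in[0,\tau_1]$, compactly supported in $\{0<w<1\}$, with the following property.

Let $Z_\tau$, $0\leq\tau\leq T\leq\tau_1$, be a family of vector fields indexed by $(\kappa,s)$ and piecewise continuous in $\tau$. Suppose that it is compactly supported in $(-2,-1)\times Q_0$, vanishes for $s\leq s_0$, and satisfies $|\dd_wZ^q_\tau|\leq c$. Let $\theta(s)\in[0,1]$ be $0$ for $s\leq s_0/2$ and $1$ for $s\geq s_0$. Then the time--$T$ map of $Z_\tau+\theta E_\tau$ is a limit of words whose slices lie between $F$ and $F+T\beta$.
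\end{lemma}

\begin{proof}
Choose $\tau_1$ and a compact neighbourhood $Q_1$ of $Q_0$ consisting of ample points for all the slices $F+\tau\beta$, $\tau\leq\tau_1$. We work in the coordinates adapted to $F+\tau\beta$, write $A$ for $A^{F+\tau\beta}$, and omit $\tau$ from the notation. There are a function $g^0(w,q)\in[0,1]$ and a linear form $R(w,q)$ on $\R^{d-1}$, smooth also in $\tau$ and compactly supported in $(0,1)\times Q_1$, such that
$$\int g^0A\,dw=0,\qquad \int R(v)A\,dw=v\ \mbox{ for }q\in Q_0,\qquad |R(v)|\leq Cg^0|v|.$$
Indeed, locally in $(\tau,q)$ there are bump functions $b_j(w)\geq0$ such that the vectors $v_j=\int b_jA\,dw$ positively span. Choose smoothly a linear relation among the $v_j$ with strictly positive coefficients, and a linear expression of $v$ in terms of the $v_j$. The corresponding combinations of the $b_j$ are $g^0$ and $R(v)$. Patch with a partition of unity and rescale $g^0$.

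Set $c=1/(8C)$, and fix a function $\mu(x)\in[0,1]$ supported in $(-3,-1/2)$ and equal to $1$ on $[-2,-1]$. For $x\in[-3,-1/2]$ define
$$g_x=\tfrac18\theta\mu(x)g^0-R\big(\dd_wZ^q(x,q)\big),\qquad G_x(w,q)=\int_0^wg_xA\,dw'.$$
Then $0\leq g_x\leq\beta/4$. Moreover $G_x=0$ for $w\leq0$, and $G_x=-\dd_wZ^q(x,q)$ for $w\geq1$.

For small $\e>0$, the affine map $w\mapsto(w-x)/\e$ is the time--one map of an affine vector field. Cut this field off outside of $[-7/2,2]$, and also away from $Q_1$, to obtain a field $u_x\dd_w$ compactly supported in the chart. Over $Q_1$ its time--one map still sends $[x,x+\e]$ affinely onto $[0,1]$. We go forward along one slice and return along a slightly higher one. By \eqref{eq:variation}, the resulting \emph{pass} satisfies
\begin{equation}\label{eq:pass}
\exp(-u_xY_{F+\tau\beta+\nu g_x})\circ\exp(u_xY_{F+\tau\beta})=\id+\nu\Big(G_x(w,q)-G_x\big(\tfrac{w-x}{\e},q\big)\Big)+O(\nu^2)
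\end{equation}
in every $C^l$--norm, as $\nu\to0$ with $\e$ fixed. For $s\leq s_0/2$ we have $g_x=0$, and the pass is the identity whatever $u_x$ is. We use this interval to scale $u_x$ down to zero at $s=0$, so that the pass is a word.

Now integrate the first order term of \eqref{eq:pass} in $x$. Since $\int\dd_wZ^q(x,q)\,dx=0$,
$$\int G_x\,dx=\theta E,\qquad\mbox{where}\quad E=\tfrac18\Big(\int\mu\Big)\int_0^wg^0A\,dw'.$$
The field $E$ is compactly supported in $\{0<w<1\}$ and does not depend on $Z$. For the other term, as $\e\to0$,
$$-\int G_x\big(\tfrac{w-x}{\e},q\big)dx=-\int G_{w-y}\big(\tfrac y\e,q\big)dy\ \lr\ \int_{y>0}\dd_wZ^q(w-y,q)\,dy=Z^q(w,q).$$
In the middle expression no derivative in $(w,q)$ falls on $y/\e$. By dominated convergence the limit therefore holds in $C^\infty$, uniformly in $\tau$ and the parameters.

Fix a small $\e$, and then a Riemann sum with small step $\Delta$ approximating these integrals. Divide $[0,T]$ into steps of length $\nu$. In each step perform one pass for each node of the Riemann sum, with $\nu\Delta$ in place of $\nu$, and increase $\tau$ by $\nu\Delta/4$ after each pass. As $g_x\leq\beta/4$, the slices never move down, and the total increase of $\tau$ is less than $\nu$. Complete the step with the time--$\nu$ map of the $w$--component of $Z$, which is a shear along the current slice.

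The word thus obtained is a first order integration scheme for a vector field which is as $C^\infty$--close as we wish to $Z_\tau+\theta E_\tau$. It converges to the flow of that field as $\nu\to0$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Take the slices of Lemma \ref{lem:ample}, and compact sets $Q_i$ of ample points for $F_i$ whose interiors cover $Q$. Let $h$ be an $\eta$--small family supported in $W\times Q$. Group its pieces according to a grid of mesh $\eta$ in the variable $q$. For small $\eta$ this writes $h$ as a commuting product of a bounded number of families $H$, each supported in a union of sets $W\times B(q_l,r)$, where $r=O(\eta)$ and the balls $B(q_l,2r)$ are disjoint and lie in a single $Q_i$. Here and below, the bounds are independent of $\eta$ and $h$.

Define the \emph{cost} of a time--dependent family of fields $Z$ as the time integral of $\sup|\dd_wZ^q|$, the supremum being taken over space and parameters. We claim that each $H$ is generated at cost $O(\eta)$.

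Let $\chi$ equal $1$ on $[0,1]$ and be supported in $[0,2)$, and let $\alpha(w)$ equal $1$ on $W$ and be supported in $(-2,-1)$. Flow for time $\log2$ along each of the fields
$$-\alpha(w)\sum_l\chi\big(2^j|q-q_l|/r\big)(q-q_l),\qquad j=0,\dots,N-1.$$
The resulting diffeomorphism $\zeta$ contracts $W\times B(q_l,r)$ by the factor $2^{-N}$ in the variable $q$. Once switched on, both $\zeta$ and $\zeta^{-1}$ have cost $O(\sum2^{-j}r)=O(r)$, uniformly in $N$. On the other hand, $H$ is generated by some family of fields supported in the sets $W\times B(q_l,r)$: write it as a product of the $C^1$--small families $H_{\kappa,js/m}H_{\kappa,(j-1)s/m}^{-1}$, with $m$ large, and join each of them linearly to the identity. Conjugation by $\zeta$ multiplies the cost of these fields by $2^{-N}$. The claim follows from $H=\zeta^{-1}(\zeta H\zeta^{-1})\zeta$, with $N$ large.

Concatenate the fields belonging to $Q_i$, and reparametrise time so that $|\dd_wZ^q|\leq c$. Their total duration is $O(\eta)$, so Lemma \ref{lem:controller} applies to them between $F_i$ and $F_i+\tau_0\beta$. The flows of the fields $E$ are supported in $\{0<w<1\}$, and hence commute with all the $H$. By Lemma \ref{lem:words}, a family $eh$ is attainable during the times $(-\delta,\delta/2)$, where $e$ is a product of flows of the fixed fields $E$, scaled by $\theta\in[0,1]$, for times $O(\eta)$. Thus $e$ is $C^1$--close to the identity, uniformly in $h$. For small $\eta$, Lemma \ref{lem:correction} realises $e^{-1}$ during $(\delta/2,\delta)$.
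\end{proof}

\subsection{Tracks}\label{ssec:tracks}

Any based family is a product of $\eta$--small ones. This does not yet prove Proposition \ref{prop:plug}, because the number of factors grows as $\eta\to0$, whereas $\eta$ depends on the time allotted to each factor. We shall instead cover long distances along horizontal curves which are allowed to travel backwards in $t$.

\begin{definition}
A \emph{track} in an interval $J$ is a finite sequence of smooth compact arcs $(t_i(x),p_i(x))$ in $J\times\R^d$ such that $p_i'=\pm Y_{t_i}(p_i)$ and $p_{i+1}$ starts where $p_i$ ends. A corner is \emph{ascending} if the initial value of $t_{i+1}$ is greater than the final value of $t_i$. A function on $\R^d$ \emph{increases} along the track if it has positive derivative along each closed arc $p_i$.
\end{definition}

Write the coordinates of $\R^d$ as $(x_1,\hat x)$, and consider a segment $I=[a,b]\times\{0\}$.

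\begin{lemma}\label{lem:track}
For every open interval $J$ there is a function $f$ near $I$, equal to $x_1$ on the $x_1$--axis, with the following property. In any neighbourhood of $I$ there are a track in $J$ with ascending corners, running from $(a,0)$ to $\{f>b\}$, and a diffeomorphism $k$, such that $f\circ k$ increases along the track. Moreover, $k$ is the end of an isotopy supported in disjoint and arbitrarily small balls, away from the ends of the track.
\end{lemma}

\begin{proof}
Shrink $J$ so that, for each $p$ near $I$, the vectors $Y_t(p)$ with $t\in J$ lie in an open half--space. Choose $t_1,\dots,t_m\in J$ such that the $Y_{t_i}$ span along $I$. The matrix $G=\sum Y_{t_i}Y_{t_i}^T$ is then positive definite near $I$. Along the axis put $\ell=G^{-1}e_1/\langle G^{-1}e_1,e_1\rangle$, and define $f=x_1+\sum_{j\geq2}\ell_j(x_1)x_j$.

On the axis, the field $\sum(Y_{t_i}f)Y_{t_i}=G\ell$ is a positive multiple of $e_1$. Therefore, following the fields $(Y_{t_i}f)Y_{t_i}$ cyclically for very short equal times produces a path from $(a,0)$ to $\{f>b\}$ that is as close to $I$ as we wish. Each of its arcs is either constant, and we discard it, or satisfies $Y_{t_i}f\neq0$ throughout. We obtain a track along which $f$ increases. It remains to repair its corners.

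We use the following operation. Let $p$ be a corner, with incoming and outgoing velocities $v_-$ and $v_+$, and let $\lambda$ be a covector which is positive on both. Put
$$\tilde f(x)=f(x)+\chi(x)\,(\lambda-df_p)(x-p),$$
where $\chi$ is a logarithmic cut--off: it equals $1$ near $p$, is supported in a tiny ball, and $|x-p||d\chi|$ is uniformly small. Near $p$, the differential $d\tilde f$ is close to the segment joining $df_p$ and $\lambda$. So $\tilde f$ increases along the track and, like $f$, along the lines parallel to $v_+$ near $p$. Moving points along these lines gives a diffeomorphism $k$ with $\tilde f=f\circ k$, supported and isotopic to the identity in the tiny ball. Now insert at $p$ a very short arc on whose velocities $\lambda$ is positive, and continue from its end with the same functions $t_i(x)$ and signs as before. The later arcs change by a $C^1$--small amount, and therefore $\tilde f$ increases along the new track. This can be done at several corners simultaneously.

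Consider a non--ascending corner, with times $t_+\leq t_-$ and $v_+=\sigma Y_{t_+}(p)$, $\sigma=\pm1$. Since $d\geq3$, there is a time $t_*>t_-$ in $J$ such that $v_*=\sigma Y_{t_*}(p)$ is not in the span of $v_-$ and $v_+$. Some covector is then positive on these three vectors, and we can insert a short arc with velocity $\sigma Y_{t_*}$. Do so at all the non--ascending corners. Each is replaced by an ascending corner followed by a corner from $\sigma Y_{t_*}$ to $\sigma Y_{t_+}$.

At this second corner all the vectors $\sigma Y_t$ lie in an open half--space. Apply the operation again, in much smaller balls, to insert an arc with sign $\sigma$ along which $t$ decreases from $t_*$ to $t_+$, being constant near both ends. The inserted arc and its two neighbours merge into one smooth arc, and all the remaining corners are ascending.
\end{proof}

A \emph{slide} is a compactly supported diffeomorphism of $\R^d$ that changes only one coordinate. It is \emph{forward} if it never decreases that coordinate, and \emph{backward} if it never increases it. A \emph{tube} is the product of a bounded open interval in that coordinate with an open cube in the others.

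\begin{lemma}\label{lem:tube}
Let $H$ be a based family of forward slides supported in a tube $N$ whose cross--section has diameter less than $\eta/10$, and let $J$ be a bounded open interval. There is a product $g$ of five diffeomorphisms, each the end of an $\eta$--small isotopy supported in $N$, such that $gHg^{-1}$ is attainable in $J\times N$.
\end{lemma}

\begin{proof}
Let $I=[a,b]\times\{0\}$ be a segment of the axis of $N$ such that $H$ is supported in $\{a<x_1<b\}$. Take $f$ from Lemma \ref{lem:track}, and use $(f,\hat x)$ as coordinates on a very thin cylinder in $N$ around $I$. Let $\Gamma$ be the projection to $\R^d$ of a track given by that lemma inside the cylinder. As $f\circ k$ increases along it, $\Gamma$ is an embedded arc. Denote its smooth arcs by $\Gamma_i$, the corner between $\Gamma_i$ and $\Gamma_{i+1}$ by $z_i$, and set $f_i=f(k(z_i))$.

\emph{The slabs.} Extend the time function of $\Gamma_i$ to a slice $F_i$ near it. Since the corners ascend, there are disjoint neighbourhoods $O_i$ of the $z_i$ and intervals $J_i$ with $F_i<\overline{J_i}<F_{i+1}$ on $\overline{O_i}$. Let $\Omega_i$ be a thin slab around $F_i$, over a thin neighbourhood of $\Gamma_i$. We may arrange that $O_i$ meets only the bases of $\Omega_i$ and $\Omega_{i+1}$, and that these bases meet one another only inside the $O_i$. Then each slab in the list
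\begin{equation}\label{eq:list}
\Omega_1,\quad J_1\times O_1,\quad\Omega_2,\quad J_2\times O_2,\quad\dots
\end{equation}
precedes all the later ones. By Proposition \ref{prop:small}, there are open balls $B_i$ around the $z_i$ such that every based family supported in $B_i$ is attainable in $J_i\times O_i$.

\emph{The conjugation.} Choose $\e$ so small that the part $|f\circ k-f_i|\leq2\e$ of $\Gamma$ lies in $B_i$. Round the corners inside $B_i\cap\{|f\circ k-f_i|<\e/2\}$, keeping $f\circ k$ increasing, to get a smooth arc $\tilde\Gamma$. Near it, choose a vector field $\Lambda$ tangent to $\tilde\Gamma$, with $\Lambda(f\circ k)=1$, and parallel to $Y_{F_i}$ where $f_{i-1}+\e\leq f\circ k\leq f_i-\e$. For the first and last arcs one of these inequalities is omitted.

Write $k_*\Lambda=\dd_f+Z_f(\hat x)$, and cut off $Z$ away from $k(\tilde\Gamma)$. Let $\Psi_f$, $f\in[a,b]$, be the isotopy of the cross--section of the cylinder that it generates, with $\Psi_a=\id$. Define $\Psi(f,\hat x)=(f,\Psi_{\vartheta(f)}(\hat x))$, where $\vartheta:\R\lr[a,b]$ is the identity near an interval containing the $x_1$--range of the support of $H$, and equals $a$ outside of a compact subset of $(a,b)$. Finally, let $\zeta$ be a diffeomorphism supported in $N$, preserving $x_1$, that contracts the support of $H$ strongly towards the axis by a homothety in $\hat x$. Set $g=k^{-1}\Psi\zeta$.

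The diffeomorphism $\Psi$ is the end of an isotopy $\Psi^r$ of the cylinder that preserves $f$. Choose $\chi:\R\lr[0,1]$ such that the supports of $\chi$ and $1-\chi$ are each a disjoint union of very short intervals. Then $\Psi$ is the product of the ends of the $\eta$--small isotopies $\Psi^{r\chi(f)}$ and $\Psi^{\chi(f)+r(1-\chi(f))}(\Psi^{\chi(f)})^{-1}$. The same argument applies to $\zeta$, with $x_1$ in place of $f$. Together with $k^{-1}$, this makes five factors.

\emph{The factorisation.} The family $S=\zeta H\zeta^{-1}$ consists of forward slides in the coordinate $f$, supported as close to $I$ as we wish. Let $\chi_1,\dots,\chi_{m-1}$ be non--decreasing functions of $f$ which pass from $0$ to $1$ in the successive intervals
$$[f_1-2\e,f_1-\e],\quad[f_1+\e,f_1+2\e],\quad[f_2-2\e,f_2-\e],\quad\dots,$$
and put $\chi_0=1$ and $\chi_m=0$. On each line $\hat x=\mathrm{const}$ define $S_j$ by
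$$S_j^{-1}=(1-\chi_j)S^{-1}+\chi_j\id.$$
This is a diffeomorphism, because $\chi_j'\cdot(\id-S^{-1})\geq0$. Thus $S=S_m$ is the ordered product of the based families $S_jS_{j-1}^{-1}$. These are supported, alternately, in $\{f_{i-1}+\e\leq f\leq f_i-\e\}$ and in $\{|f-f_i|\leq2\e\}$.

Near the support of $S$, the map $k^{-1}\Psi$ takes the axis to $\tilde\Gamma$ and the lines parallel to it to orbits of $\Lambda$. If the contraction is strong enough, conjugating by this map turns the factors of the first kind into shears along $F_i$, attainable in $\Omega_i$. It turns those of the second kind into families supported in $B_i$. Their order is that of \eqref{eq:list}, and so their product $gHg^{-1}$ is attainable.
\end{proof}

\subsection{Extension}\label{ssec:extension}

We can now prove Proposition \ref{prop:plug}.

\subsubsection{A single box}\label{sssec:single}

We claim that, in any box, a based family $h$ supported in an open cube $O$ is attainable in $J\times O$ for every bounded open interval $J$. By Lemma \ref{lem:rank} we may assume that $\SD$ has rank two near the closure of $J\times O$, which is the only region we shall use.

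Subdividing in $s$ as before, $h$ is a product of $C^1$--small based families. Changing one coordinate at a time, each of these is a product of $d$ families of small slides. A family $S$ of small slides is the product $(SS_+^{-1})S_+$ of a backward and a forward family, where $S_+$ is a fixed forward slide supported in $O$, switched on, with $S_+\geq S$. Backward slides become forward after reflecting a coordinate. Since these factors can be given consecutive subintervals of $J$, it suffices to treat a family of forward slides $x_1\mapsto x_1+u(x)$.

Fix a compact cube $K\sse O$ containing its support in the interior. Divide $J$ into $11\cdot2^{d-1}$ consecutive intervals, and choose $\eta$ so that Proposition \ref{prop:small} holds for $K$ in each of them. Take a partition of unity $\rho_1,\dots,\rho_{2^{d-1}}$ in the variable $\hat x$, each function being supported in a disjoint union of very small open cubes. The successive quotients of the slides
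$$x_1\mapsto x_1+(\rho_1+\dots+\rho_j)(\hat x)\,u(x)$$
are $2^{d-1}$ families of forward slides $H$. Each is supported in a disjoint union of tubes in $K$, with cross--sections of diameter less than $\eta/10$.

Apply Lemma \ref{lem:tube} in all the tubes of $H$ at once, and write $H=g^{-1}(gHg^{-1})g$. Of the eleven intervals available for $H$, the first five serve for the $\eta$--small factors of $g$, the sixth is the one used in Lemma \ref{lem:tube}, and the last five serve for $g^{-1}$. This proves the claim.

\subsubsection{Families of boxes}

Let $\SD_\kappa=\iota_\kappa^*\SD$, let $O$ be an open cube containing the support of $h$, and put $m=\dim P$. Fix consecutive intervals $J_0,\dots,J_{m+1}$ with disjoint closures. Consider the based family
$$H_{(\kappa,\alpha),s}=h_{\kappa,\min(\alpha+s,1)}\circ h_{\kappa,\alpha}^{-1},\qquad\alpha\in[0,1].$$
For each $\kappa_0\in P$ and $j\leq m$, Subsection \ref{sssec:single} provides plugs for $\SD_{\kappa_0}$, supported in $J_j\times O$, whose holonomies approximate $H$ as closely as we wish. For $\kappa$ near $\kappa_0$, their orthogonal projections to $\SD_\kappa$ are still plugs with these properties.

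Refine the resulting covering of $P$ by $m+1$ collections of pairwise disjoint open sets. Let $\rho_0,\dots,\rho_m$ be a partition of unity with $\rho_j$ supported in the $j$th collection. In $J_j\times O$ use the corresponding plug, with $\alpha=s(\rho_0+\dots+\rho_{j-1})(\kappa)$ and with $s\rho_j(\kappa)$ in place of $s$. This plug is trivial where $\rho_j=0$, so it is defined and continuous over all of $P$. The product of the diffeomorphisms $H$ telescopes, and we get a based family of plugs for $\SD_\kappa$ whose holonomy is as close as we wish to $h_{\kappa,s}$.

Regularity can only fail on a compact set on which $s>0$ and which lies over the slabs $J_j\times O$, $j\leq m$. Lemma \ref{lem:genericity} removes it by a small perturbation in those slabs. Lastly, Lemma \ref{lem:correction} corrects the holonomy exactly, by a plug in $J_{m+1}\times\overline O$. This plug is $C^\infty$--close to $\dd_t$ and is therefore regular. Proposition \ref{prop:plug} is proved, and with it Theorems \ref{thm:existence}, \ref{thm:main} and \ref{thm:lifting}.\hfill$\square$

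\section{Legendrian Flows in Dimension Three}\label{sec:three}

The hypothesis $n\geq4$ was used twice: to avoid the origin in Lemma \ref{lem:ample}, and to find a third direction in Lemma \ref{lem:track}. It cannot be removed, because of a rotation obstruction of the kind studied in \cite{Pi}.

\begin{proposition}
Every line field on a $3$--manifold is homotopic to a line field which is tangent to no contact structure.
\end{proposition}

\begin{proof}
Work in a ball where the line field is spanned by a vector field $X$. After a compactly supported homotopy, $X$ has two closed orbits $\gamma_\pm$ in the ball. Trivialise $TM/\langle X\rangle$ over the ball. Add to $X$ rapid rotations around $\gamma_+$ and $\gamma_-$, supported in thin tubes. This is a homotopy of non--singular fields, along which the trivialisation can be continued without changing it on $\gamma_\pm$. Choosing the senses of rotation suitably, the linearised flow turns every normal line by a positive total angle along $\gamma_+$, and by a negative total angle along $\gamma_-$.

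A plane field containing $X$ defines a normal line field over the ball, and its total turning along both closed curves is zero. Relative to the linearised flow, it must therefore turn negatively at some point of $\gamma_+$ and positively at some point of $\gamma_-$. The contact condition states that this relative speed never vanishes, which is impossible on a connected ball.
\end{proof}

Thus Theorem \ref{thm:existence} fails for every contact $3$--manifold that carries a Legendrian line field.

\end{document}
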